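\documentclass{article}
\usepackage{amsmath,amssymb,mathptmx}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\thit}{t_{\mathrm{hit}}}
\newcommand{\tcov}{t_{\mathrm{cov}}}
\begin{document}

\title{Maximum and minimum of local times for random walk on an arbitrary graph}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Lupu and Zhai showed that the local times of a reversible random walk are
stochastically dominated by the square of a shifted Gaussian free field.
We prove a converse for maxima and minima, with arbitrary site-dependent thresholds.
It holds on every finite network and at every time, and its constants are universal.
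One consequence is that the largest value of (time spent at $x$)$/\pi(x)$ at time $u$ is
$(1+o(1))(\sqrt{u}+\sqrt{\tcov})^2$ whenever $u$ is much larger than the maximal hitting time.
Here $\pi$ is the stationary law and $\tcov$ is the expected cover time.
Another is that, on every graph, the thick, thin and late points of the walk are all counted by
the level sets of the free field.
\end{abstract}
\textit{MSC 2020}: 60J55; 60J27; 60G70; 60G15\\
\textit{Keywords}: Local times; Gaussian free fields; Thick points; Cover times; Loop soups.

\section{Introduction} \label{intro}
The generalized second Ray--Knight theorem of Eisenbaum, Kaspi, Marcus, Rosen, and Shi
\cite{EKMRS} relates the local times of a reversible random walk to the Gaussian free field (GFF).
Ding, Lee, and Peres \cite{DLP} used it to show that the maximum of the GFF gives
the cover time of any graph up to a constant factor.
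Ding \cite{Di} found the sharp constant for trees and bounded degree graphs.
Zhai \cite{Z} found it for all graphs whose hitting times are small compared with the cover time,
by means of a stochastic domination also proved by Lupu \cite{Lu} (see Remark \ref{rem-RK}).

The domination bounds local times from above only, so it cannot produce frequently visited points.
Their existence has been proved for one family of graphs at a time.
Dembo, Peres, Rosen, and Zeitouni \cite{DPRZ1} settled the conjecture of
Erd\H{o}s and Taylor \cite{ET} on the most visited site of the planar walk.
Abe \cite{A1} found the maximum, the minimum, and the numbers of thick and thin points
on the two-dimensional torus at multiples of the cover time.
In that paper the upper bound on thick points is a short consequence of the domination,
while the lower bound needs a multiscale second moment computation.
Jego \cite{J} treated a broad class of graphs with two-dimensional behavior, and the lattices
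$\mathbb{Z}^d$ with $d \ge 3$.
Much finer results exist for special graphs: see \cite{AB} for level sets in planar domains,
\cite{A2, BL} for the maximum on regular trees, and \cite{LS, Zh, DRZ} for limit laws
of two-dimensional cover times.
These works rely on the geometry of the graph at hand.
Okada \cite{O} asked how far the law of the local times is from that of the GFF at a given time.

In this paper, we answer this question for extreme values, on all finite networks and at all times.
We show that the domination can be reversed if the walk is given an additional time
of the order of the maximal hitting time.
In particular, the estimates of \cite{A1} turn out to be instances of laws that hold on every graph.

We need some notation.
A network is a finite set $V$, $|V| \ge 2$, with symmetric conductances $c_{xy} \ge 0$, $c_{xx}=0$,
whose positive entries form a connected graph.
Set $c_x := \sum_y c_{xy}$, $\vol := \sum_x c_x$, and $\pi(x) := c_x/\vol$.
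Let $X$ be the continuous-time walk that jumps from $x$ to $y$ at rate $c_{xy}/c_x$.
Let $T_x$ be the hitting time of $x$ and set
$$L_u(x) := \int_0^u 1_{\{X_v = x\}} dv, \qquad
\thit := \max_{x,y} E_x[T_y], \qquad \tcov := \max_x E_x[\max_y T_y].$$
The walk starts from an arbitrary vertex $o$. The inverse local time and the normalized
local time field are
$$\tau_t := \inf\{u \ge 0 : L_u(o) > c_o t\}, \qquad \ell_t(x) := L_{\tau_t}(x)/c_x .$$
The GFF $(h_x)_{x \in V}$ is the centered Gaussian field with $h_o = 0$ and covariance
$G(x,y) := E_x[L_{T_o}(y)]/c_y$. Set
$$\sigma^2 := \max_x G(x,x), \qquad M := \EE \max_x h_x, \qquad
g_t(x) := \tfrac12 (h_x + \sqrt{2t})_+^2 .$$
Since $G(x,x)$ is the effective resistance between $o$ and $x$, the commute time identity gives
\begin{equation} \label{commute}
\thit/2 \le \vol \cdot \sigma^2 \le 2 \thit .
\end{equation}

\begin{rem} \label{rem-RK}
The theorem of \cite{EKMRS} states that, if $h$ is independent of the walk, then
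\begin{equation} \label{RK}
\ell_t + \tfrac12 h^2 = \tfrac12 (h + \sqrt{2t})^2 \quad \text{in law}.
\end{equation}
The domination of \cite[Theorem 3]{Lu} and \cite[Theorem 3.1]{Z} states that
\begin{equation} \label{dom}
\PP(\ell_t \in A) \le \PP(g_t \in A) \quad \text{for every increasing Borel set } A \subset \mathbb{R}^V.
\end{equation}
The obstacle to a converse is the term $h^2/2$ in (\ref{RK}).
Its maximum is of order $M^2$, which is the order of the local times themselves at the cover time.
\end{rem}

The main result is the following.

\begin{thm} \label{main}
Let $\varepsilon \in (0, 1/2]$ and $s := 400 \sigma^2 \log(1/\varepsilon)$.
For every network, $t \ge 0$, $S \subset V$, and $d : S \to [0,\infty)$, the following hold.\\
(i) \hfill
$\PP(\ell_{t+s}(x) > d(x) \text{ for some } x \in S)
\ge \PP((1-\varepsilon) g_t(x) > d(x) \text{ for some } x \in S) - \varepsilon .$ \hfill\mbox{}\\
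(ii) \hfill
$\PP(\ell_{t+s}(x) > d(x) \text{ for all } x \in S)
\ge \PP(g_t(x) > d(x) + \varepsilon \sigma^2 \text{ for all } x \in S) - \varepsilon .$ \hfill\mbox{}
\end{thm}

Neither the size of the graph nor $M$ enters these bounds.
The value of $s$ is optimal up to the constant, and the theorem is false for general
increasing events (see Remark \ref{rem-sharp}).
Its first application does not mention the GFF.

\begin{thm} \label{maxmin}
There are universal constants $c_1, c_2 > 0$ such that for every network, $\lambda \ge 1$, and
$u \ge c_1 \lambda \thit$, the following hold with probability at least $1 - c_1 e^{-\lambda}$:
\begin{align}
\Bigl| \max_{x} \sqrt{L_u(x)/\pi(x)} - (\sqrt{u} + \sqrt{\tcov}) \Bigr|
&\le c_1 \sqrt{\lambda \thit} + c_1 e^{-c_2 \sqrt{\lambda u/\thit}} \sqrt{\tcov}, \label{eq-max}\\
\Bigl| \min_{x} \sqrt{L_u(x)/\pi(x)} - (\sqrt{u} - \sqrt{\tcov})_+ \Bigr|
&\le c_1 \sqrt{\lambda \thit}. \label{eq-min}
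\end{align}
\end{thm}

The new part is the lower bound on the maximum.
The other three bounds follow from the methods of \cite{DLP, Di, Z}, and we include their short proofs.
Letting $\lambda \to \infty$ slowly in (\ref{eq-max}) gives the next statement.

\begin{cor} \label{cor-ET}
For any sequence of networks and times $u$ with $u/\thit \to \infty$,
$$\frac{\max_x L_u(x)/\pi(x)}{(\sqrt{u} + \sqrt{\tcov})^2} \to 1 \quad \text{in probability}.$$
In particular, if $\thit \ll u \ll \tcov$, then $\max_x L_u(x)/\pi(x)$ is asymptotic to $\tcov$.
\end{cor}

Thus the cover time can be read off from the most visited site, long before the graph is covered.
This accounts for a coincidence in two dimensions.
The most visited site of a planar walk of $N^2$ steps has about $\frac{4}{\pi}(\log N)^2$ visits
\cite{DPRZ1}, and the cover time of $\mathbb{Z}_N^2$ is about $\frac{4}{\pi}N^2(\log N)^2$ \cite{DPRZ2}.

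We turn to level sets. Define thick points, thin points, and high points of the GFF by
\begin{align*}
\mathcal{L}^+(t,b) &:= \{x : \sqrt{2\ell_t(x)} \ge \sqrt{2t} + b\}, \quad b \ge 0,\\
\mathcal{L}^-(t,b) &:= \{x : \sqrt{2\ell_t(x)} \le \sqrt{2t} - b\}, \quad 0 \le b \le \sqrt{2t},\\
\mathcal{H}(b) &:= \{x : h_x \ge b\}, \quad b \in \mathbb{R}.
\end{align*}
The set $\mathcal{L}^-(t,\sqrt{2t})$ consists of the late points, those not yet visited at time $\tau_t$.

\begin{cor} \label{cor-level}
Let $\varepsilon \in (0,1/2]$ and $t \ge s' := 800\sigma^2 \log(1/\varepsilon)$, and set
$\Delta := 2s'/\sqrt{2t} + \varepsilon(\sqrt{2t} + b)$.
For any finite measure $\mu$ on $V$, put $F(b) := \EE e^{-\mu(\mathcal{H}(b))}$. Then
\begin{align}
F(b) &\le \EE e^{-\mu(\mathcal{L}^+(t,b))} \le F(b+\Delta) + \varepsilon, \label{eq-thick}\\
F(b-\Delta) - \varepsilon &\le \EE e^{-\mu(\mathcal{L}^-(t,b))} \le F(b). \label{eq-thin}
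\end{align}
\end{cor}

At times comparable to the cover time, the maximum can be located more precisely.

\begin{thm} \label{mean}
There is a universal constant $c_1$ such that for every network and $t \ge \sigma^2$,
$$0 \le \sqrt{2t} + M - \EE \max_x \sqrt{2\ell_t(x)} \le c_1 \sigma^2 (\sqrt{t} + M)/t .$$
\end{thm}

For $t = \theta M^2/2$ with any fixed $\theta > 0$, the error is $O(\sigma^2/M)$.
By (\ref{dom}), the same bound holds for the $L^1$-Wasserstein distance between the laws of
$\max_x \sqrt{2\ell_t(x)}$ and $\sqrt{2t} + \max_x h_x$.

\begin{rem} \label{rem-torus}
Take $V = \mathbb{Z}_N^2$ with conductances $1/4$, and $t_\theta := \frac{4}{\pi}\theta(\log N)^2$ as in \cite{A1}.
Both $\sigma^2$ and $M$ are of order $\log N$, so the error in Theorem \ref{mean} is $O(1)$.
In Corollary \ref{cor-level}, $\varepsilon = 1/\log N$ gives $\Delta = O(\log\log N)$ for $b = O(\log N)$.
For $\alpha \in (0,1)$, the number of late points at time $\tau_{t_\alpha}$ is $N^{2-2\alpha+o(1)}$
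with high probability \cite{DPRZ3}.
Take for $\mu$ the counting measure times a power of $N$.
Then (\ref{eq-thin}) shows that $\mathcal{H}(\sqrt{2t_\alpha})$ has size $N^{2-2\alpha+o(1)}$.
By (\ref{eq-thick}) and (\ref{eq-thin}), so do $\mathcal{L}^+(t_\theta, \sqrt{2t_\alpha})$ for $\theta > 0$
and $\mathcal{L}^-(t_\theta, \sqrt{2t_\alpha})$ for $\theta \ge \alpha$.
With $\sqrt{\alpha} = |\sqrt{\theta \pm 2\eta\sqrt{\theta}} - \sqrt{\theta}|$,
these are the exponents of \cite[Theorem 1.2]{A1}.
\end{rem}

\begin{rem} \label{rem-sharp}
Join $o$ to $n$ hubs and each hub to $k$ leaves of its own, with unit conductances, so that $\sigma^2 = 2$.
As $k \to \infty$, with probability tending to one every hub has a leaf with $g_0 > 4$.
The hubs are visited before $\tau_t$ independently, each with probability $1 - e^{-t}$.
With $n = 1$ and $t = 0$, we see that Theorem \ref{main}(i) requires $s \ge \log(1/\varepsilon)$.
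With $n$ large, we see that the theorem has no analogue for the increasing event
``every hub has a leaf with value above $1$''.

Now take $n = 1$ and attach one more vertex to $o$ by an edge of conductance $k$.
Then $\thit \asymp k$ and $\tcov \asymp k \log k$, and the hub is unvisited at time $Kk$
with probability at least $e^{-K}$.
Hence the assumption $u/\thit \to \infty$ in Corollary \ref{cor-ET} cannot be dropped.
\end{rem}

Here is the idea behind Theorem \ref{main}(i).
Write $\Lambda$ for the term $h^2/2$ in (\ref{RK}).
Suppose that a vertex is selected by looking only at the sum $\ell_s + \Lambda$, and that the walk
has visited it.
However large the sum is there, with probability at least $1/\sqrt{2}$ the walk has
contributed at least half of it.
At such a vertex,
$$\ell_s + (1-2\eta)\Lambda \ge (1-\eta)(\ell_s + \Lambda).$$
A time $s$ of order $\sigma^2$ is enough to make the selected vertex visited.
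So if $(1-\eta)\Lambda$ is likely to exceed the threshold somewhere, then so is
$\ell_s + (1-2\eta)\Lambda$.
We absorb $\ell_s$ into the threshold and repeat.
The deficit $\eta$ doubles at each successful step, and after about $\log(1/\varepsilon)$ steps
the field $\Lambda$ has disappeared.

Section \ref{sec-prelim} contains the tools.
The two parts of Theorem \ref{main} are proved in Sections \ref{sec-max} and \ref{sec-min},
and the remaining statements in Section \ref{sec-appl}.
The letter $C$ denotes a universal constant that may change from line to line.
Whenever we select a maximizer or a minimizer, ties are broken by a fixed ordering of $V$.

\section{Preliminary lemmas} \label{sec-prelim}
The first lemma is the Gaussian concentration inequality; see \cite[Chapters 2 and 7]{Le}.

\begin{lem} \label{conc}
If $Z : \mathbb{R}^V \to \mathbb{R}$ is $1$-Lipschitz for the supremum norm, then
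$\mathrm{Var}\, Z(h) \le \sigma^2$ and, for $y \ge 0$ and either sign,
$$\PP(\pm(Z(h) - \EE Z(h)) \ge y) \le e^{-y^2/(2\sigma^2)} .$$
\end{lem}

The excursions of $X$ from $o$, indexed by normalized local time at $o$, form a Poisson process.
Hence $(\ell_t)_{t \ge 0}$ has independent, stationary, nonnegative increments.
For $x \ne o$, let $K_x$ be the number of excursions before $\tau_t$ that visit $x$.
It is Poisson with mean $t/G(x,x)$, and each of these excursions contributes to $\ell_t(x)$ an independent
exponential variable with mean $G(x,x)$. We set $K_o := \infty$.

Independently of $X$, take the Markovian loop soup of intensity $1/2$ for the walk killed at $o$,
with one-point loops included \cite{LJ}.
Let $\Lambda(x)$ be the total time that the loops spend at $x$, divided by $c_x$.
By Le Jan's isomorphism, $\Lambda$ has the law of $h^2/2$.
For $A \subset V$, the loops that avoid $A$ are independent of the others.
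Their occupation field is distributed as half the square of the GFF vanishing on $A \cup \{o\}$,
whose variances are at most $\sigma^2$.
Two vertices belong to the same \emph{cluster} if a finite chain of intersecting loops joins them.
The clusters partition $V \setminus \{o\}$. Set
$$\Theta_t := \ell_t + \Lambda .$$
We will use the signed form of (\ref{RK}), which comes from Lupu's metric graph construction.

\begin{thm}[{\cite{Lu}; see \cite[Section 2.3]{ALS}}] \label{iso}
Let $t > 0$. On an extension of the probability space there is a field $\varphi$ with the law of
$h + \sqrt{2t}$ such that $\Theta_t = \varphi^2/2$, and such that $\varphi > 0$ on every cluster containing
a vertex visited by $X$ before $\tau_t$.
\end{thm}

The next lemma describes how $\Theta_t(x)$ is shared between the walk and the loops.
It rests on the Gamma process structure of the local times at a single point, which is familiar
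from the theory of loop soups \cite{LJ, ABJL}.
What matters here is that the conditioning is on the whole field.

\begin{lem} \label{share}
Let $t > 0$, $x \ne o$, and $k \ge 1$.
Conditionally on $K_x = k$ and on $(\Theta_t(y))_{y \in V}$, the ratio $\Lambda(x)/\Theta_t(x)$ has the
$\mathrm{Beta}(1/2, k)$ law.
In particular, its conditional mean is $1/(2k+1)$, and it is at most $1/2$ with conditional probability
at least $1/\sqrt{2}$.
\end{lem}
{\it Proof.}
Write $R := G(x,x)$, and regard all fields as functions on $V \setminus \{o\}$.
Start a walk at $x$. In the scale of normalized local time at $x$, its excursions from $x$ that visit $o$
arrive at rate $1/R$, independently of the other excursions.
Delete them, and let $Y_r$ be the normalized local time field of the remaining path when its value at $x$
reaches $r$.
Then $(Y_r)_{r \ge 0}$ has independent stationary increments and $Y_r(x) = r$.
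Let $\Gamma_\alpha$ denote a Gamma variable with shape $\alpha$ and scale $R$.

Cut an excursion from $o$ that visits $x$ at its first arrival at $x$ and at its last departure from $x$.
The three pieces are independent, and the field of the middle piece has the law of $Y_{\Gamma_1}$,
with $\Gamma_1$ independent of $Y$.
Thus, given $K_x = k$,
\begin{equation} \label{dec-walk}
\ell_t = W + Y_{\Gamma_k} \quad \text{in law},
\end{equation}
where $W$, $Y$, $\Gamma_k$ are independent and $W(x) = 0$.

We claim that, similarly,
\begin{equation} \label{dec-loop}
\Lambda = \Lambda' + Y'_{\Gamma_{1/2}} \quad \text{in law},
\end{equation}
where $\Lambda'$ is half the square of the GFF vanishing on $\{o,x\}$, $Y'$ is a copy of $Y$,
and $\Lambda'$, $Y'$, $\Gamma_{1/2}$ are independent.
For $v \ge 0$, set $G_v := (G^{-1} + \mathrm{diag}\, v)^{-1}$ and define $\psi(v)$ by
$\EE e^{-\langle v, Y_r \rangle} = e^{-r\psi(v)}$.
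The Feynman--Kac formula gives
$$G_v(x,x) = \int_0^\infty e^{-r/R - r\psi(v)} dr = \frac{R}{1 + R\psi(v)} .$$
By Gaussian integration and Cramer's rule,
$$\EE e^{-\langle v, \Lambda \rangle} = \Bigl(\frac{\det G_v}{\det G}\Bigr)^{1/2}
= \Bigl(\frac{G_v(x,x)}{R}\Bigr)^{1/2} \EE e^{-\langle v, \Lambda' \rangle}
= \EE e^{-\Gamma_{1/2}\psi(v)} \cdot \EE e^{-\langle v, \Lambda' \rangle}.$$
This proves (\ref{dec-loop}).

Take the variables in (\ref{dec-walk}) and (\ref{dec-loop}) to be independent.
Given $(\Gamma_k, \Gamma_{1/2})$, the sum $Y_{\Gamma_k} + Y'_{\Gamma_{1/2}}$ has the law of
$Y_{\Gamma_k + \Gamma_{1/2}}$. Therefore, given $K_x = k$,
$$\Bigl(\Theta_t, \frac{\Lambda(x)}{\Theta_t(x)}\Bigr)
= \Bigl(W + \Lambda' + Y_{\Gamma_k + \Gamma_{1/2}}, \frac{\Gamma_{1/2}}{\Gamma_k + \Gamma_{1/2}}\Bigr)
\quad \text{in law}.$$
The last ratio is $\mathrm{Beta}(1/2,k)$ and is independent of $\Gamma_k + \Gamma_{1/2}$,
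which proves the first assertion.
This law decreases stochastically in $k$, and for $k = 1$ its distribution function is $\sqrt{y}$. $\Box$

\medskip
The last two statements serve only to pass to real time.
The first is a version of \cite[Lemma 2.1]{Di}.

\begin{lem} \label{time}
Let $t, y > 0$. If $y \ge t$, then $\PP(\tau_t \ge \vol \cdot y) \le e^{-(\sqrt{y} - \sqrt{t})^2/\sigma^2}$.
If $y \le t$, the same bound holds for $\PP(\tau_t \le \vol \cdot y)$.
\end{lem}
{\it Proof.}
We have $\tau_t/\vol = \sum_x \pi(x) \ell_t(x)$. For $\beta < 1/\sigma^2$, Jensen's inequality gives
$$\EE e^{\beta \tau_t/\vol} \le \sum_x \pi(x) \exp\Bigl\{\frac{t\beta}{1 - \beta G(x,x)}\Bigr\}
\le \exp\Bigl\{\frac{t\beta}{1 - \beta\sigma^2}\Bigr\}.$$
Apply the exponential Chebyshev inequality with $\beta = (1 - \sqrt{t/y})/\sigma^2$. $\Box$

\begin{thm}[\cite{Z}] \label{cover}
For every network, $|\sqrt{\tcov} - M\sqrt{\vol/2}| \le C\sqrt{\thit}$.
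\end{thm}
Indeed, integrating the tail bound of \cite[Theorem 1.1]{Z}, which is proved there for networks, gives
$|\tcov - \vol \cdot M^2/2| \le C \vol \cdot (\sigma M + \sigma^2)$. It remains to use (\ref{commute}).

\section{Proof of Theorem \ref{main}(i)} \label{sec-max}
Fix a nonempty $S \subset V$. For $d : S \to \mathbb{R}$ and $w \in [0,1]$, define
$$q(d,w) := \PP(w\Lambda(x) > d(x) \text{ for some } x \in S).$$
This function is nonincreasing in $d$, and $q(d,0)$ is the indicator that $d$ takes a negative value.
In expressions such as $q(d - \ell_s, w)$, the average is over $\Lambda$ only.
The theorem follows from two propositions.

\begin{prop} \label{start}
Let $w \in (0,1)$, $\varepsilon \in (0,1/2]$, and $s_1 := 4\sigma^2 \log(4/\varepsilon)$.
If $q(d,w) \ge \varepsilon$, then
$$\PP(q(d - \ell_{s_1}, w) \ge 1/4) \ge 1 - \varepsilon/3 .$$
\end{prop}

\begin{prop} \label{double}
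Let $w \in (0,1)$, $w' := (2w-1)_+$, and $s_0 := 25\sigma^2$. If $q(d,w) \ge 1/4$, then
$$\PP(q(d - \ell_{s_0}, w') \ge 1/4) \ge 1/2 .$$
\end{prop}

{\it Proof of Theorem \ref{main}(i) via Propositions \ref{start} and \ref{double}.}
We first show that, for every $d : S \to \mathbb{R}$,
\begin{equation} \label{core-max}
\PP(\ell_s(x) > d(x) \text{ for some } x \in S) \ge q(d, 1-\varepsilon) - \varepsilon .
\end{equation}
It suffices to assume $q(d,1-\varepsilon) \ge \varepsilon$ and to show that the left-hand side is at least
$1 - \varepsilon$. Set
$$\lambda := \log(1/\varepsilon), \qquad k := \lceil \log_2(1/\varepsilon) \rceil, \qquad
w_j := (1 - 2^j \varepsilon)_+ \quad (0 \le j \le k).$$
Then $w_k = 0$, and for $j < k$ we have $w_j \in (0,1)$ and $w_{j+1} = (2w_j - 1)_+$.

By Proposition \ref{start}, the event $B := \{q(d - \ell_{s_1}, w_0) \ge 1/4\}$ has probability at least
$1 - \varepsilon/3$. On $B$, define for $n \ge 0$
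$$J_n := \max\{j \le k : q(d - \ell_{s_1 + n s_0}, w_j) \ge 1/4\}.$$
Local times increase, so $J_n$ is well defined and nondecreasing in $n$.
Condition on the walk up to time $\tau_{s_1 + ns_0}$, and apply Proposition \ref{double} to the threshold
$d - \ell_{s_1 + ns_0}$ and to the next increment of $\ell$.
If $J_n < k$, it shows that $J_{n+1} \ge J_n + 1$ with conditional probability at least $1/2$. Hence
$$\EE[2^{-J_n}; B, J_n < k] \le (3/4)^n .$$
For $n := \lceil 11\lambda \rceil$ we obtain
$$\PP(B, J_n < k) \le 2^{k-1}(3/4)^n \le \varepsilon^{-1} \varepsilon^3 \le \varepsilon/2 .$$
On $B \cap \{J_n = k\}$, the function $d - \ell_{s_1 + ns_0}$ takes a negative value.
Since $\lambda \ge \log 2$, we have $s_1 + ns_0 \le 400\lambda\sigma^2 = s$. This proves (\ref{core-max}).

Now condition on $\ell_t$, and apply (\ref{core-max}) to the threshold $d - \ell_t$ and the increment
$\ell_{t+s} - \ell_t$. After averaging,
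$$\PP(\ell_{t+s}(x) > d(x) \text{ for some } x \in S)
\ge \PP(\ell_t(x) + (1-\varepsilon)\Lambda(x) > d(x) \text{ for some } x \in S) - \varepsilon .$$
We have $\ell_t + (1-\varepsilon)\Lambda \ge (1-\varepsilon)\Theta_t$.
By (\ref{RK}), $\Theta_t$ has the law of $\frac12(h + \sqrt{2t})^2$, which is at least $g_t$. $\Box$

\medskip
It remains to prove the propositions.
Both are trivial if $d$ takes a negative value, so we assume $d \ge 0$. Set
$$b(x) := \sqrt{2d(x)/w}, \qquad Z(f) := \max_{x \in S}(f(x) - b(x)), \qquad m := \EE Z(h).$$
The function $Z$ is increasing and $1$-Lipschitz, and $Z(f + a) = Z(f) + a$ for constants $a$.
Since $Z(|h|) = \max\{Z(h), Z(-h)\}$, we have $q(d,w) = \PP(Z(|h|) > 0) \le 2\PP(Z(h) > 0)$.
Lemma \ref{conc} then gives
\begin{equation} \label{m-lower}
m \ge -\sigma\sqrt{2\log(2/q(d,w))}.
\end{equation}
By (\ref{RK}), for every $r \ge 0$ and $y \in \mathbb{R}$,
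\begin{equation} \label{Z-shift}
\PP(Z(\sqrt{2\Theta_r}) \le y) \le \PP(Z(h) + \sqrt{2r} \le y).
\end{equation}

{\it Proof of Proposition \ref{start}.}
By (\ref{m-lower}), $m + \sqrt{2s_1} \ge \sigma\sqrt{2\log(4/\varepsilon)}$.
Since $\ell_{s_1} + w\Lambda \ge w\Theta_{s_1}$, Lemma \ref{conc} and (\ref{Z-shift}) give
$$\EE[1 - q(d - \ell_{s_1}, w)] \le \PP(Z(\sqrt{2\Theta_{s_1}}) \le 0) \le \varepsilon/4 .$$
The claim follows from Markov's inequality. $\Box$

\medskip
{\it Proof of Proposition \ref{double}.}
Write $\ell := \ell_{s_0}$ and $\Theta := \Theta_{s_0}$.
Let $x_*$ be the maximizer of $\sqrt{2\Theta(x)} - b(x)$ over $S$. It is a function of $\Theta$.

We first show that $x_*$ is likely to be visited.
We have $\sqrt{2s_0} > 7\sigma$, and (\ref{m-lower}) gives $m > -3\sigma$.
By (\ref{Z-shift}) and Lemma \ref{conc},
$$\PP(Z(\sqrt{2\Theta}) \le m + 4\sigma) \le e^{-9/2}, \qquad
\PP(Z(\sqrt{2\Lambda}) > m + 3\sigma) \le 2e^{-9/2}.$$
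Outside these two events,
$$\sqrt{2\Theta(x_*)} - b(x_*) > m + 4\sigma > \max\{0, \sqrt{2\Lambda(x_*)} - b(x_*)\},$$
so that $w\Theta(x_*) > d(x_*)$ and $\ell(x_*) > 0$. Consequently the event
$$D := \{w\Theta(x_*) > d(x_*),\ K_{x_*} \ge 1\}$$
has probability at least $1 - 3e^{-9/2} > 0.96$.

For each $x$, the event $D \cap \{x_* = x\}$ is determined by $\Theta$ and $K_x$.
We apply Lemma \ref{share} when $x \ne o$, use $\Lambda(o) = 0$ when $x = o$, and sum over $x$. This gives
$$\PP(D,\ \Lambda(x_*) \le \ell(x_*)) \ge 0.96/\sqrt{2} > 2/3 .$$
On this event, since $w - w' \le 1 - w$,
$$\ell(x_*) + w'\Lambda(x_*) = w\Theta(x_*) + (1-w)\ell(x_*) - (w - w')\Lambda(x_*)
\ge w\Theta(x_*) > d(x_*).$$
Thus $\EE\, q(d - \ell, w') > 2/3$. As $q \le 1$, it follows that
$$\PP(q(d - \ell, w') \ge 1/4) \ge \frac{2/3 - 1/4}{3/4} > \frac12 . \qquad \Box$$

\section{Proof of Theorem \ref{main}(ii)} \label{sec-min}
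Throughout this section, $\lambda := \log(1/\varepsilon) \ge \log 2$.
The main step says that a set on which the GFF can stay away from zero has a small expected maximum.

\begin{prop} \label{width}
Let $U \subset V$ be nonempty. If $\PP(\Lambda(x) > \varepsilon\sigma^2 \text{ for all } x \in U) \ge \varepsilon$, then
$$\EE \max_{x \in U} h_x \le 5\sigma\sqrt{\lambda}.$$
\end{prop}

{\it Proof of Theorem \ref{main}(ii) via Proposition \ref{width}.}
We claim that, for every $d : S \to \mathbb{R}$,
\begin{equation} \label{core-min}
\PP(\ell_s > d \text{ on } S) \ge \PP(\Lambda > d + \varepsilon\sigma^2 \text{ on } S) - \varepsilon .
\end{equation}
Given this, we condition on $\ell_t$ and use the threshold $d - \ell_t$, as in Section \ref{sec-max}. We get
$$\PP(\ell_{t+s} > d \text{ on } S) \ge \PP(\Theta_t > d + \varepsilon\sigma^2 \text{ on } S) - \varepsilon,$$
and the theorem follows from (\ref{RK}).

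To prove (\ref{core-min}), we may assume that the probability on its right-hand side is at least $\varepsilon$
and that $U := \{x \in S : d(x) \ge 0\}$ is nonempty.
It is enough to show that the event
$$B := \{\ell_s(x) \le d(x) \text{ for some } x \in U\}$$
has probability at most $\varepsilon$.
For $x \in U$ we have $\varepsilon \le \PP(\Lambda(x) > d(x)) \le e^{-d(x)/\sigma^2}$, so $d(x) \le \lambda\sigma^2$.
Moreover, Proposition \ref{width} applies to $U$.

We now use the independence of $\ell_s$ and $\Lambda$ in the way that \cite{DLP} does for the upper bound
on cover times.
On $B$, let $x$ be the first vertex of $U$ with $\ell_s(x) \le d(x)$.
Given the walk, $\Lambda(x) \le \sigma^2/2 \le \lambda\sigma^2$ with probability at least $1/2$,
and then $\Theta_s(x) \le 2\lambda\sigma^2$.
Since $\sqrt{2s} \ge 9\sigma\sqrt{\lambda}$, (\ref{RK}), Proposition \ref{width}, and Lemma \ref{conc} give
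$$\tfrac12 \PP(B) \le \PP\bigl(\min_{x \in U} |h_x + \sqrt{2s}| \le 2\sigma\sqrt{\lambda}\bigr)
\le \PP\bigl(\max_{x \in U} (-h_x) \ge 7\sigma\sqrt{\lambda}\bigr) \le e^{-2\lambda} \le \varepsilon/2 . \qquad \Box$$

{\it Proof of Proposition \ref{width}.}
The assumption forces $o \notin U$. Let $N$ be the number of clusters that meet $U$.
We first show that
\begin{equation} \label{few}
\PP(N \le \varepsilon^{-2}) \ge \varepsilon/2 .
\end{equation}
Let $v_1$ be the first vertex of $U$ and $\mathcal{C}_1$ its cluster.
As long as possible, let $v_{i+1}$ be the first vertex of
$U \setminus (\mathcal{C}_1 \cup \dots \cup \mathcal{C}_i)$ and $\mathcal{C}_{i+1}$ its cluster.
Fix sets $A_1, \dots, A_i$ with union $A \not\supset U$.
The event $\{\mathcal{C}_1 = A_1, \dots, \mathcal{C}_i = A_i\}$ and the values of $\Lambda$ on $A$
depend only on the loops that meet $A$.
On this event, $v_{i+1}$ is a deterministic vertex, and $\Lambda(v_{i+1})$ is produced by the loops that avoid $A$.
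Its conditional law is therefore that of $r\xi^2/2$, with $\xi$ standard normal and $r \le \sigma^2$.
The same is true for $i = 0$.

For $0 \le y \le 1$, concavity gives $\PP(|\xi| \le y) \ge y\,\PP(|\xi| \le 1) \ge y^2/2$.
Hence, at each step, $\Lambda(v_{i+1}) \le \varepsilon\sigma^2$ with conditional probability at least $\varepsilon$.
It follows that
$$\PP(N > \varepsilon^{-2},\ \Lambda > \varepsilon\sigma^2 \text{ on } U)
\le (1 - \varepsilon)^{\varepsilon^{-2}} \le e^{-1/\varepsilon} \le \varepsilon/2 .$$
Together with the assumption, this proves (\ref{few}).

Next let $t := 3\lambda\sigma^2$.
A given vertex is unvisited at time $\tau_t$ with probability at most
$e^{-t/\sigma^2} = \varepsilon^3 \le \varepsilon^2/2$.
The walk is independent of the loops.
So, given the loops and on $\{N \le \varepsilon^{-2}\}$, it visits all of $v_1, \dots, v_N$
before $\tau_t$ with probability at least $1/2$.
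When it does, the field $\varphi$ of Theorem \ref{iso} is positive on $U$.
By (\ref{few}) and the symmetry of $h$,
$$\PP\bigl(\max_{x \in U} h_x < \sqrt{2t}\bigr) \ge \varepsilon/4 \ge e^{-3\lambda}.$$
Lemma \ref{conc} now yields
$\EE\max_{x \in U} h_x \le \sqrt{2t} + \sigma\sqrt{6\lambda} = 2\sigma\sqrt{6\lambda} \le 5\sigma\sqrt{\lambda}$. $\Box$

\section{Proofs of Theorems \ref{maxmin}, \ref{mean} and Corollary \ref{cor-level}} \label{sec-appl}

{\it Proof of Theorem \ref{maxmin}.}
We first work at time $\tau_t$, where $t \ge 400^2 \lambda\sigma^2$. Put $\bar{M} := M/\sqrt{2}$.
By (\ref{dom}) and Lemma \ref{conc}, each of the bounds
\begin{equation} \label{upper}
\max_x \sqrt{\ell_t(x)} \le \sqrt{t} + \bar{M} + \sigma\sqrt{\lambda}, \qquad
\min_x \sqrt{\ell_t(x)} \le (\sqrt{t} - \bar{M})_+ + \sigma\sqrt{\lambda}
\end{equation}
fails with probability at most $e^{-\lambda}$.

At the minimizer of $\ell_t$, we have $\Lambda \le \sigma^2$ with conditional probability at least $1/2$
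given the walk.
Also, $\min_x \sqrt{\Theta_t(x)} < \sqrt{t} - \bar{M} - \sigma\sqrt{\lambda}$ has probability at most
$e^{-\lambda}$, by (\ref{RK}) and Lemma \ref{conc}.
Thus, with probability at least $1 - 2e^{-\lambda}$,
\begin{equation} \label{lower-min}
\min_x \sqrt{\ell_t(x)} \ge (\sqrt{t} - \bar{M})_+ - 2\sigma\sqrt{\lambda}.
\end{equation}

For the lower bound on the maximum, take
$$\varepsilon := \exp(-\sqrt{\lambda t}/\sigma) \le e^{-\lambda}, \qquad \text{so that} \qquad
s = 400\sigma\sqrt{\lambda t} \le t .$$
Apply Theorem \ref{main}(i) at time $t - s$, with $S = V$ and a constant threshold, and then Lemma \ref{conc}.
With probability at least $1 - 2e^{-\lambda}$,
$$\max_x \sqrt{\ell_t(x)} \ge (1 - \varepsilon)(\sqrt{t-s} + \bar{M} - \sigma\sqrt{\lambda})_+ .$$
We have $\sqrt{t-s} \ge \sqrt{t} - 400\sigma\sqrt{\lambda}$ and $\varepsilon\sqrt{t} \le \sigma$. Hence, on the same event,
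\begin{equation} \label{lower-max}
\max_x \sqrt{\ell_t(x)} \ge \sqrt{t} + \bar{M} - 402\sigma\sqrt{\lambda} - e^{-\sqrt{\lambda t}/\sigma} \bar{M}.
\end{equation}

Now let $u \ge c_1\lambda\thit$ and $t_\pm := (\sqrt{u/\vol} \pm \sigma\sqrt{\lambda})^2$.
If $c_1$ is large, (\ref{commute}) shows that $t_- \ge 400^2\lambda\sigma^2$ and
$t_-/\sigma^2 \ge u/(8\thit)$.
By Lemma \ref{time}, $\tau_{t_-} \le u \le \tau_{t_+}$ with probability at least $1 - 2e^{-\lambda}$, and then
$$\vol \cdot \ell_{t_-}(x) \le L_u(x)/\pi(x) \le \vol \cdot \ell_{t_+}(x) \quad \text{for all } x.$$
Use (\ref{upper}) at $t_+$, use (\ref{lower-min}) and (\ref{lower-max}) at $t_-$, and multiply by $\sqrt{\vol}$.
By (\ref{commute}), $\sigma\sqrt{\vol} \le \sqrt{2\thit}$.
By Theorem \ref{cover}, $\bar{M}\sqrt{\vol}$ is within $C\sqrt{\thit}$ of $\sqrt{\tcov}$.
This gives (\ref{eq-max}) and (\ref{eq-min}). $\Box$

\medskip
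{\it Proof of Corollary \ref{cor-level}.}
The first inequality in (\ref{eq-thick}) and the second in (\ref{eq-thin}) follow from (\ref{dom})
and the symmetry of $h$.

For the other two, let $S$ be an independent random set that contains each $x$ independently with probability
$1 - e^{-\mu(\{x\})}$. Then $\PP(S \cap A = \emptyset) = e^{-\mu(A)}$ for every $A \subset V$.
Given $S$, we apply Theorem \ref{main} at time $t_0 := t - s'$, with $\varepsilon^2$ in place of $\varepsilon$.
Write $a := \sqrt{2t}$, and note that $a \ge \sqrt{2}\sigma$ and $\sqrt{2t_0} \ge a - 2s'/a$.

If $x \in \mathcal{H}(b + \Delta)$, then $h_x + \sqrt{2t_0} \ge (1 + \varepsilon)(a + b)$, and so
$(1 - \varepsilon^2) g_{t_0}(x) > (a+b)^2/2$. Part (i) with $d = (a+b)^2/2$ therefore gives
$$\PP(S \cap \mathcal{L}^+(t,b) \ne \emptyset) \ge \PP(S \cap \mathcal{H}(b + \Delta) \ne \emptyset) - \varepsilon^2 .$$
This is the second inequality in (\ref{eq-thick}).

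If $b \le a$ and $h_x > -b + \Delta$, then $h_x + \sqrt{2t_0} > a - b + \sqrt{2}\varepsilon\sigma$, and so
$g_{t_0}(x) > (a-b)^2/2 + \varepsilon^2\sigma^2$. Part (ii) with $d = (a-b)^2/2$ therefore gives
$$\PP(S \cap \mathcal{L}^-(t,b) = \emptyset) \ge \PP(h > -b + \Delta \text{ on } S) - \varepsilon^2
= F(b - \Delta) - \varepsilon^2 .$$
This is the first inequality in (\ref{eq-thin}). $\Box$

\medskip
{\it Proof of Theorem \ref{mean}.}
The first inequality follows from (\ref{dom}), because $\max_x h_x \ge h_o = 0$.

For the second, write $a := \sqrt{2t}$, let $x_*$ be the maximizer of $\Theta_t$, and set
$\Phi := \sqrt{2\Theta_t(x_*)}$ and $K := K_{x_*}$.
By (\ref{RK}), $\Phi$ has the law of $\max_x |h_x + a|$. Thus
$$\EE\Phi \ge a + M, \qquad (\EE\Phi^2)^{1/2} \le a + 2(M + \sigma) \le C(a + M).$$
With $\rho := \Lambda(x_*)/\Theta_t(x_*)$, we have
$\sqrt{2\ell_t(x_*)} = \Phi\sqrt{1 - \rho} \ge \Phi(1 - \rho)$.
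We apply Lemma \ref{share} on each event $\{x_* = x\}$, noting that $\rho = 1$ if $K = 0$ and $\rho = 0$ if $x_* = o$.
This gives
\begin{equation} \label{loss}
a + M - \EE\max_x \sqrt{2\ell_t(x)} \le \EE[\Phi\rho] = \EE\Bigl[\frac{\Phi}{2K+1}\Bigr].
\end{equation}

It remains to show that $K$ is large.
Keep each excursion before $\tau_t$ independently with probability $1/4$, and keep all the loops.
On $V \setminus \{o\}$, the resulting field has the law of $\Theta_{t/4}$.
If $x_* \ne o$, then with conditional probability $4^{-K}$ all the excursions through $x_*$ are kept,
and the value at $x_*$ is unchanged.
Put $k := a^2/(128\sigma^2)$ and $y := M + 3a/4$. By (\ref{RK}) and Lemma \ref{conc},
$$\EE[4^{-K}; \Phi \ge y] \le \PP\bigl(\max_x |h_x + a/2| \ge y\bigr) \le 2e^{-4k},
\qquad \PP(\Phi < y) \le e^{-4k}.$$
Hence $\PP(K \le k) \le (1 + 2 \cdot 4^k) e^{-4k} \le 3e^{-2k}$.
By the Cauchy--Schwarz inequality, the right-hand side of (\ref{loss}) is at most
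$$(\EE\Phi^2)^{1/2} \Bigl(\frac{1}{2k} + \sqrt{3}\, e^{-k}\Bigr) \le \frac{C(a + M)}{k}
\le \frac{C\sigma^2(\sqrt{t} + M)}{t} . \qquad \Box$$

\end{document}
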